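\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\q}{\mathfrak q}
\newcommand{\LL}{\mathrm L}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newenvironment{claimproof}[1]{\noindent\emph{Proof of Claim \ref{#1}.}}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Torsion-free C$^*$-simple property (T) groups\\ that are not W$^*$-superrigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
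\noindent
We construct two non-isomorphic groups that are finitely presented, torsion-free, C$^*$-simple and have property (T), and whose von Neumann algebras are isomorphic. Their reduced C$^*$-algebras are stably isomorphic. Thus Connes' rigidity conjecture remains false when torsion and amenable normal subgroups are both excluded.

The groups act on a CAT($-1$) complex and commensurate a free abelian subgroup of rank $32$. The isomorphism is assembled from theta line bundles on the tori dual to the conjugates of this subgroup. We also obtain a group with the same properties whose II$_1$ factor has an automorphism that is not induced by the group.
\end{abstract}

\section{Introduction}

A countable group $G$ acts on $\ell^2G$ by the left translations $u_g$. The norm closure of their span is the \emph{reduced C$^*$-algebra} $C_r^*(G)$, and its weak closure is the \emph{group von Neumann algebra} $\LL(G)$. Both carry the trace $\tau(u_g)=\delta_{g,1}$. For $G\neq1$, the algebra $\LL(G)$ is a II$_1$ factor exactly when $G$ is \emph{icc}, meaning that its nontrivial conjugacy classes are infinite. The group $G$ is \emph{W$^*$-superrigid} if $\LL(G)\cong\LL(H)$ implies $G\cong H$, and \emph{C$^*$-superrigidity} is defined in the same way.

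All icc amenable groups have the same factor \cite{Co76}. At the other extreme, Connes showed that property (T) strongly restricts the symmetries of $\LL(G)$ \cite{Co80}, and he conjectured that every icc property (T) group is W$^*$-superrigid \cite{Co82}. The first W$^*$-superrigid groups were found in \cite{IPV13}, and the first with property (T) in \cite{CIOS23}. For groups with trivial amenable radical, $\tau$ is the only trace on $C_r^*(G)$ \cite{BKKO17}, and W$^*$-rigidity then yields C$^*$-rigidity \cite{CI18}. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite{AMCFQ26} recently separated the two notions, using infinite direct sums of torsion-free groups.

Connes' conjecture was disproved in August 2026 by OpenAI \cite{OA26} and, independently, by Zhou \cite{Zh26}. Their groups have an infinite abelian normal subgroup of exponent $2$ or $4$, and the isomorphisms come from non-additive homeomorphisms of its Pontryagin dual. So these examples combine the two classical sources of non-rigidity, torsion and amenable normal subgroups. Groups with neither feature can fail to be superrigid, as shown in \cite{AMCFQ26} and by Curda, Hua and Slutsky \cite{CHS26}. However, those examples are infinite direct sums or free products, and so cannot have property (T).

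This leaves a natural repair of the conjecture: restrict it to torsion-free groups with trivial amenable radical. We show that the repaired conjecture is false too. Recall that $G$ is \emph{C$^*$-simple} if $C_r^*(G)$ is simple. Such a group has trivial amenable radical, and in particular it is icc.

\begin{thm}\label{main}
There exist finitely presented, torsion-free, C$^*$-simple groups $G$ and $H$ with property (T) such that $G\not\cong H$, while
\[
\LL(G)\cong\LL(H)\qquad\text{and}\qquad C_r^*(G)\otimes\mathcal K\cong C_r^*(H)\otimes\mathcal K .
\]
\end{thm}

\noindent To our knowledge, no torsion-free counterexample with trivial amenable radical was previously known.

\subsection{Main results}

Fix an odd prime $p$ and $d\geq1$. Let $M=\Z[1/p]^{2d}\subset V=\R^{2d}$, with the standard symplectic form $\omega$. A \emph{lattice} will mean a finitely generated subgroup $A<M$ with $A[1/p]=M$. Its dual $A^\vee=\{v\in V:\omega(v,A)\subset\Z\}$ is again a lattice, and every lattice maps onto $M/2M$.

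\begin{defn}\label{system}
A \emph{lattice system} consists of the following data.
\begin{enumerate}
\item[(i)] A countable simply connected simplicial complex $Z$ whose vertices have integer \emph{types}, adjacent vertices having different types. We write $x<y$ if $x,y$ are adjacent and $x$ has the smaller type.
\item[(ii)] A countable group $S$ acting on $Z$ preserving types, and acting linearly on $M$ preserving $\omega$.
\item[(iii)] Lattices $A_x$, indexed by the vertices of $Z$, such that $A_x^\vee\subset A_x$, $A_{sx}=sA_x$ for $s\in S$, and $A_x\subset A_y$ whenever $x<y$.
\end{enumerate}
Let $N$ be the quotient of the free product of the $A_x$ obtained by identifying $A_x$ with its image in $A_y$ whenever $x<y$. The natural homomorphism $N\to M$ is injective on each $A_x$. The \emph{group} of the system is $\Pi=N\rtimes S$.

For a simplex $\sigma$ of $Z$, or a point $\eta$ in its interior, put $A_\sigma=A_\eta=A_x$, where $x$ is the vertex of $\sigma$ of least type. The \emph{development} of the system is
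\[
X=(N\times Z)/\!\sim,\qquad (g,\eta)\sim(g',\eta)\iff g^{-1}g'\in A_\eta .
\]
It contains $Z$ and carries an action of $\Pi$. The system is \emph{non-positively curved} if $Z$ has an $S$-invariant piecewise Euclidean or piecewise hyperbolic metric, with finitely many shapes, for which $X$ is CAT(0).
\end{defn}

Each system determines two finite index subgroups of $\Pi$. The form $\omega$ reduces to a nondegenerate alternating form on $M/2M$. Fix $\q\colon M/2M\to\F_2$ with $\q(a+b)=\q(a)+\q(b)+\omega(a,b)$. For $s\in S$ define $\kappa(s)\in M/2M$ by
\begin{equation}\label{kappa}
\q(s^{-1}a)+\q(a)=\omega(\kappa(s),a),\quad\text{for all }a\in M/2M.
\end{equation}
Then $\kappa(st)=\kappa(s)+s\kappa(t)$. Let $\pi\colon\Pi\to(M/2M)\rtimes S$ be the natural surjection, and set
\begin{equation}\label{GH}
G=\pi^{-1}\{(0,s):s\in S\},\qquad H=\pi^{-1}\{(\kappa(s),s):s\in S\}.
\end{equation}

\begin{thm}\label{iso}
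For every non-positively curved lattice system there is an automorphism of $\LL(\Pi)$ that maps $\LL(G)$ onto $\LL(H)$. Moreover, $C_r^*(G)$ is isomorphic to a full corner of $\mathbb M_{d+1}(C_r^*(H))$.
\end{thm}

When $Z$ is a point, $N$ is an abelian normal subgroup and Theorem \ref{iso} is a short computation with a single line bundle. That case may well be known, and we claim no novelty for it. The point of the theorem is that the lattices need only be \emph{commensurated} by $\Pi$. The next result shows that this leaves room for both property (T) and C$^*$-simplicity.

\begin{thm}\label{example}
For every sufficiently large prime $p$ there is a non-positively curved lattice system with $d=16$ such that:
\begin{enumerate}
\item[(a)] $\Pi$ is finitely presented and torsion-free, and has property (T);
\item[(b)] every finite index subgroup of $\Pi$ is C$^*$-simple;
\item[(c)] $G\not\cong H$.
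\end{enumerate}
\end{thm}

\noindent The properties in (a) pass to finite index subgroups, so Theorem \ref{main} follows from Theorems \ref{iso} and \ref{example}. The same construction shows that Jones' conjectural description of the automorphisms of property (T) group factors \cite{Jo00} fails in this class of groups.

\begin{cor}\label{aut}
For $\Pi$ as in Theorem \ref{example}, some automorphism of $\LL(\Pi)$ is not of the form $u_g\mapsto\chi(g)wu_{\delta(g)}w^*$, with $\chi$ a character of $\Pi$, $\delta\in\mathrm{Aut}(\Pi)$, and $w\in\LL(\Pi)$ a unitary.
\end{cor}

Our groups are commensurable with each other and contain $\Z^{32}$. We do not address torsion-free hyperbolic groups, and we do not know whether $C_r^*(G)\cong C_r^*(H)$ without stabilization.

Several ingredients come from earlier work. The cocycle $\kappa$ is classical. It is used for $\Sp_4(\F_2)$ in \cite{Zh26}, and a closely related class underlies the isocategorical finite groups of Etingof and Gelaki \cite{EG01}. The line bundles are those of the Appell--Humbert theorem \cite{Mu70}. Commensurated abelian subgroups that are not virtually normal are familiar from the Baumslag--Solitar and Leary--Minasyan groups \cite{LM21}, which do not have property (T). We use the standard device of creating negative curvature by branching, and we choose the branching at random as in \cite{BL06}. Property (T) is proved by the spectral method of \cite{Zu96,BS97,DJ02}.

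\paragraph{Outline of the paper.} Section \ref{groups} constructs the lattice system and proves parts (a) and (b) of Theorem \ref{example}. Section \ref{prelim} collects the analytic preliminaries, which are used in Section \ref{isosec} to prove Theorem \ref{iso}. Section \ref{nonisosec} proves Theorem \ref{example}(c) and Corollary \ref{aut}.

\section{Preliminaries on buildings and construction of the groups}\label{groups}

Let $\Omega$ be a finite bipartite graph. In the space of functions on its edges, let $P'$ and $P''$ be the orthogonal projections onto the functions that depend only on the endpoint in the first, respectively second, class. Let $P_0$ be the projection onto the constants, and put $\varepsilon(\Omega)=\|P'P''-P_0\|$. This number vanishes for complete bipartite graphs, and $\varepsilon(\Omega)<1$ forces $\Omega$ to be connected. If $\Omega$ is $k$-regular, then $k\varepsilon(\Omega)$ is the second singular value of the biadjacency matrix.

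\subsection{Lattices indexed by a building}

Let $W=\Q_p^4$ with its standard symplectic form, and write $L^\sharp$ for the dual of a $\Z_p$-lattice $L\subset W$. We use the following model of the Bruhat--Tits building $\B$ of $\Sp(W)$; see \cite{Ga97}. The vertices of type $i\in\{0,1,2\}$ are the $\Z_p$-lattices $L$ with $pL\subset L^\sharp\subset L$ and $[L:L^\sharp]=p^{2i}$. The simplices are the chains under inclusion. We write $L_x$ for the lattice corresponding to the vertex $x$.

The group $\Sp(W)$ is transitive on the vertices of each type. The link of a vertex of type $1$ is $K_{p+1,p+1}$. The other links are the incidence graph of a symplectic generalized quadrangle of order $p$. This graph is $(p+1)$-regular, has $m=(p+1)(p^2+1)$ vertices in each class, has girth $8$, and has second singular value $\sqrt{2p}$. If $z$ has type $2$, its neighbours of types $0$ and $1$ correspond to the Lagrangian planes and the hyperplanes of $L_z/pL_z\cong\F_p^4$.

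Let $\mathbb H(R)=R\oplus Ri\oplus Rj\oplus Rk$ denote the Hamilton quaternions over a ring $R$, and put
\[
Q_0=\{g\in\mathbb M_2(\mathbb H(\Z[1/p])):g^*g=1\}.
\]
This group acts on $\mathbb H(\Z[1/p])^2=\Z[1/p]^8$ and preserves the Euclidean form. Since $p$ is odd, $\mathbb H(\Z_p)\cong\mathbb M_2(\Z_p)$. This identifies $\Q_p^8$ with $W\otimes\Q_p^2$, the lattice $\Z_p^8$ with $\Z_p^4\otimes\Z_p^2$, and the $p$-adic group $\{g^*g=1\}$ with $\Sp(W)$. The corresponding real group is compact, so $Q_0$ is a cocompact lattice in $\Sp(W)$ \cite[Section 5.4]{PR94}.

Since $Q_0$ is residually finite and acts properly and cocompactly on $\B$, it has a finite index subgroup $Q$ whose nontrivial elements move every vertex by more than two edges. Let $\Gamma<\Sp_4(\Z)$ be the principal congruence subgroup of level $3$. It is torsion-free.

Put $M=\Z[1/p]^8\otimes\Z^4$, and let $\omega$ be the tensor product of the Euclidean and symplectic forms. This is an orthogonal sum of eight standard symplectic spaces of rank $4$, so $d=16$. The group $Q\times\Gamma$ acts on $M$ and preserves $\omega$. For a vertex $x$ of $\B$ define
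\[
A_x=\big(\Z[1/p]^8\cap(L_x\otimes\Z_p^2)\big)\otimes\Z^4 .
\]
These lattices are $\Gamma$-invariant and $Q$-equivariant. For $x<y$ we have $A_x\subset A_y$ and $A_y/A_x\cong(L_y/L_x)^8$. If $x$ has type $0$, then $L_x=g\Z_p^4$ for some $g\in\Sp(W)$, so $A_x^\vee=A_x$. Hence $A_y^\vee\subset A_y$ for every vertex $y$.

Since $Q$ is cocompact in $\Sp(W)$, no nonzero vector of $M\otimes\Q$ has a $p$-adically bounded $Q$-orbit. In particular,
\begin{equation}\label{nocore}
(M\otimes\Q)^Q=0\qquad\text{and}\qquad\textstyle\bigcap_xA_x=0 .
\end{equation}

\subsection{Two estimates on links}

Let $U=\F_p^8$ and $E=\F_p^4\otimes U$. Let $\Omega^{\rm aff}$ be the following bipartite graph. One class consists of the cosets in $E$ of the subspaces $J\otimes U$, with $J<\F_p^4$ a Lagrangian plane. The other consists of the cosets of the subspaces $K\otimes U$, with $K<\F_p^4$ a hyperplane. The edges are given by inclusion.

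\begin{lem}\label{affine}
The graph $\Omega^{\rm aff}$ has girth at least $6$, and $\varepsilon(\Omega^{\rm aff})\leq\sqrt{2p}/(p+1)$.
\end{lem}

\begin{proof}
Two distinct cosets in the second class are either disjoint or meet in a coset of $(K\cap K')\otimes U$, with $K\neq K'$. So they contain at most one common coset from the first class, and there are no $4$-cycles.

The projections defining $\varepsilon$ commute with the translation action of $E$, so we may treat each character $\chi$ of $E$ separately. The trivial character gives the quadrangle, which contributes $\sqrt{2p}/(p+1)$. A character $\chi\neq1$ is trivial on $K\otimes U$ for at most one hyperplane $K$. Hence a $\chi$-isotypic function $f$ in the range of $P''$ is nonzero on at most one of the $p+1$ edges at each vertex of the first class. Therefore $\|P'f\|\leq\|f\|/\sqrt{p+1}\leq\|f\|\sqrt{2p}/(p+1)$.
\end{proof}

Let $\ell=p^{25}$, and let $\nu$ be a $\Z/\ell$-valued function on the edges $y<z$ of $\B$ with types $1$ and $2$. For $x$ of type $0$, let $\Omega_x^\nu$ be the cover of the link of $x$ with vertices $(y,i)$, $i\in\Z/\ell$, in which $(y,i)$ is joined to $(z,i+\nu(y,z))$.

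\begin{lem}\label{voltage}
If $p$ is large enough, there is a $Q$-invariant $\nu$ such that every $\Omega_x^\nu$ has girth at least $14$ and satisfies $\varepsilon(\Omega_x^\nu)\leq1/3$.
\end{lem}

\begin{proof}
Choose $\nu$ uniformly and independently on the finitely many $Q$-orbits of edges. Fix $x$. By the choice of $Q$, the edges of its link lie in distinct orbits, so their values are independent.

In a graph of girth $8$, a cyclically reduced closed walk of length less than $16$ is an embedded cycle. So a cycle of length at most $12$ in $\Omega_x^\nu$ projects to an embedded cycle along which the alternating sum of $\nu$ vanishes. The link has at most $3(p+1)^{14}$ cycles of these lengths. Thus the girth condition fails with probability at most $3(p+1)^{14}/\ell$.

The biadjacency matrix of $\Omega_x^\nu$ is unitarily equivalent to the direct sum of the $m\times m$ matrices $T_\psi=\sum_{y<z}\psi(\nu(y,z))E_{yz}$, over the characters $\psi$ of $\Z/\ell$. Here $T_1$ is the matrix of the quadrangle. For $\psi\neq1$ the summands are independent and centred, with norm $1$ and variance parameter $p+1$. The matrix Bernstein inequality \cite[Theorem 1.6]{Tr12} gives
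\[
\mathbb P\big(\|T_\psi\|\geq t\big)\leq2m\exp\Big(\frac{-t^2/2}{p+1+t/3}\Big),
\]
which equals $2me^{-(p+1)/20}$ for $t=(p+1)/3$. Taking a union bound over $\psi$, the conclusion fails at $x$ with probability $O(p^{-11})$.

There is one such bad event for each $Q$-orbit of vertices of type $0$. A link has at most $(p+1)^4$ edges, and each of them lies in $p+1$ such links. So each event shares variables with at most $(p+1)^5$ others. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS16} finishes the proof.
\end{proof}

\subsection{The lattice system}

Fix $p\geq17$ and $\nu$ as in Lemma \ref{voltage}. Define a branched cover $\widehat\B\to\B$ as follows. Keep the vertices of type $0$, and replace every other vertex $y$ by the pairs $(y,i)$, $i\in\Z/\ell$. For $x$ of type $0$, declare $x<(y,i)$ when $x<y$. For $y,z$ of types $1,2$, declare $(y,i)<(z,j)$ when $y<z$ and $j=i+\nu(y,z)$. The simplices are the chains.

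The complex $\widehat\B$ is connected, and $Q$ acts on it freely and cocompactly. The link of a vertex $x$ of type $0$ is $\Omega_x^\nu$. The other links map isomorphically to those of $\B$.

Let $Z$ be the universal cover of $\widehat\B$, and let $\Lambda$ be the group of all lifts of elements of $Q$. It acts freely and cocompactly on $Z$, and it acts on $M$ through $\Lambda\to Q$. Put $S=\Lambda\times\Gamma$, with $\Gamma$ acting trivially on $Z$. Give each vertex of $Z$ the lattice $A_x$ of its image in $\B$. This is a lattice system. We metrize every triangle as the hyperbolic triangle with angles $\pi/7,\pi/2,\pi/3$ at the vertices of types $0,1,2$.

\begin{prop}\label{cat}
The development $X$ is a locally finite CAT($-1$) complex, and all its links satisfy $\varepsilon\leq1/3$. The action of $\Pi$ is cocompact, and the stabilizer of a simplex $\sigma\subset Z$ is $\Pi_\sigma=A_\sigma\rtimes\Gamma$. The subcomplex $Z$ is convex, and both $Z$ and $X$ are geodesically complete.
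\end{prop}

\begin{proof}
Since $Z$ is simply connected and $N$ is the colimit of the groups $A_\sigma$, the complex $X$ is simply connected \cite[II.12.20]{BH99}. The triangles of $X$ at a vertex $x\in Z$ are the translates under $A_x$ of the triangles of $Z$ at $x$. This determines the links.
\begin{itemize}
\item If $x$ has type $0$, then $A_x$ fixes these triangles. The link is one of the graphs in Lemma \ref{voltage}.
\item If $y$ has type $1$, the link is complete bipartite. One class consists of the $p^8(p+1)$ cosets in $A_y$ of the lattices $A_x$, $x<y$. The other consists of the $p+1$ vertices $z>y$.
\item If $z$ has type $2$, the link consists of the cosets in $A_z$ of the lattices $A_x$, $x<z$, with edges given by inclusion. Reducing modulo $pA_z$ identifies it with $\Omega^{\rm aff}$.
\end{itemize}
The girths are at least $14$, $4$ and $6$, respectively. Hence every cycle in a link has length at least $2\pi$, and $X$ is CAT($-1$) by the link condition \cite[II.5.4, II.5.6]{BH99}.

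The description of the stabilizers follows from the freeness of $\Lambda\curvearrowright Z$. The projection $X\to Z$ is a $1$-Lipschitz retraction, so $Z$ is convex. Neither complex has free faces, so both are geodesically complete \cite[II.5.10]{BH99}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}(a)]
The stabilizers are isomorphic to $(\Z^4)^8\rtimes\Gamma$. They are finitely presented and torsion-free. They also have property (T), being lattices in $(\R^4)^8\rtimes\Sp_4(\R)$ \cite[Sections 1.5 and 1.7]{BHV08}. Thus $\Pi$ is finitely presented by \cite{Br84}. It is torsion-free because each finite subgroup fixes a point of $X$.

To prove property (T), let $\Pi$ act unitarily on $\mathcal H$ with almost invariant unit vectors $\xi_n$. Choose representatives $t_1,\dots,t_k$ for the orbits of triangles. Let $\mathcal F$ be the Hilbert space of equivariant $\mathcal H$-valued functions on the triangles of $X$, with $\|f\|^2=\sum_j\|f(t_j)\|^2$.

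If $\sigma$ is a face of a triangle $t$ and its least type is $i$, then $[\Pi_\sigma:\Pi_t]=p^{8i}$. Consequently, when $\sigma$ runs over orbit representatives for the simplices with a given set of types, of minimum $i$, we have
\begin{equation}\label{mass}
\sum_\sigma\sum_{t\supset\sigma}\|f(t)\|^2=p^{8i}\|f\|^2 .
\end{equation}
Let $P_i$ average $f$ over the triangles that share the edge opposite to the vertex of type $i$. For $i\neq j$, let $P_{ij}$ average over the triangles that share the vertex of the third type. By \eqref{mass} and Proposition \ref{cat}, these are orthogonal projections with $P_{ij}\leq P_i,P_j$ and $\|P_iP_j-P_{ij}\|\leq1/3$.

Put $R_i=1-P_i$. The operator $R_i+R_j$ vanishes on the range of $P_{ij}$ and is at least $2/3$ on its orthogonal complement. So $(R_i+R_j)^2\geq\frac23(R_i+R_j)$, that is, $R_iR_j+R_jR_i\geq-\frac13(R_i+R_j)$. For $\Delta=R_0+R_1+R_2$ this gives $\Delta^2\geq\frac13\Delta$.

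Define $f_n\in\mathcal F$ by letting $f_n(t_j)$ be the projection of $\xi_n$ onto the $\Pi_{t_j}$-invariant vectors. Since $\Pi_{t_j}$ has property (T), we have $\|f_n(t)-\xi_n\|\to0$ for every triangle $t$. Hence $\|f_n\|^2\to k$ and $\|\Delta f_n\|\to0$. The spectral gap gives a nonzero $f\in\ker\Delta$, and $f$ agrees on any two triangles sharing an edge. Since $X$ and its links are connected, $f$ is constant. Its value is a nonzero invariant vector.
\end{proof}

\begin{lem}\label{noorbit}
The group $\Pi$ has no finite orbit in $\partial X$.
\end{lem}

\begin{proof}
Suppose a finite index subgroup fixes a point of $\partial X$. It changes the associated Busemann function by a homomorphism to $\R$, which vanishes by property (T). The Busemann function is then bounded by cocompactness, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}(b)]
Let $\Pi_1<\Pi$ have finite index. It acts cocompactly on $X$ with no finite orbit in $\partial X$. So the pairs of fixed points of its hyperbolic elements are dense in $\partial X\times\partial X$ \cite[8.2]{Gr87}. By north--south dynamics, $\Pi_1$ can move any proper closed subset of $\partial X$ into any nonempty open subset. In particular, $\partial X$ is a $\Pi_1$-boundary \cite{Gl74}. A group that acts topologically freely on one of its boundaries is C$^*$-simple \cite{KK17}. So it suffices to show that an element $g\in\Pi$ fixing a nonempty open subset of $\partial X$ pointwise is trivial.

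Fix a vertex $o\in Z$, and let $F\subset A_o$ consist of the identity and a basis. The subcomplexes $aZ$, $a\in F$, are convex and contain $o$. Their union is not $X$, since a vertex of type $1$ has $p^8(p+1)$ neighbours of type $0$ in $X$ and at most $33(p+1)$ in the union. As $X$ is geodesically complete, the closed set $\bigcup_{a\in F}a\,\partial Z$ is therefore a proper subset of $\partial X$. After conjugating, we may assume that $g$ fixes it pointwise.

An isometry of $X$ that fixes at least three boundary points fixes pointwise every line joining two of them. Each $aZ$ is a union of lines, so $g$ fixes $aZ$ pointwise. By \eqref{nocore}, the pointwise stabilizer of $Z$ is $\Gamma$. Hence $g\in\bigcap_{a\in F}a\Gamma a^{-1}$, inside $A_o\rtimes\Gamma$. This says that $g\in\Gamma$ fixes a basis of $A_o$, so $g=1$.
\end{proof}

\section{Preliminaries on group algebras and theta functions}\label{prelim}

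In this section and the next, the lattice system is arbitrary. A matrix over $C_r^*(\Pi)$ is \emph{supported on} $\Sigma\subset\Pi$ if its entries lie in the norm closed span of $\{u_g:g\in\Sigma\}$. Matrices supported on $\Sigma$ and $\Sigma'$ have a product supported on $\Sigma\Sigma'$.

For a lattice $A$, we identify $C^*(A)$ with the continuous $2A^\vee$-periodic functions on $V$ by setting
\[
u_a(v)=e^{\pi i\omega(a,v)} .
\]
This is compatible with inclusions of lattices. For $s\in S$ write ${}^sF=F\circ s^{-1}$. If $F\in C^*(A_x)\subset C_r^*(\Pi)$, then $u_sFu_s^*={}^sF\in C^*(A_{sx})$.

\begin{lem}\label{support}
Let $A$ be a lattice and $c\in M/2M$. Suppose that a continuous function $F$ on $V$ satisfies $F(v+b)=(-1)^{\omega(c,b)}F(v)$ for all $b\in A^\vee$. Then $F\in C^*(A)$, and $F$ is supported on $\{a\in A:a\equiv c\bmod2M\}$.
\end{lem}

\begin{proof}
The function $F$ is $2A^\vee$-periodic, and $u_a(v+b)=(-1)^{\omega(a,b)}u_a(v)$. So its Fourier coefficient at $a$ vanishes unless $\omega(a,b)\equiv\omega(c,b)\bmod 2$ for all $b\in A^\vee$. Since $A^\vee$ maps onto $M/2M$, this means $a\equiv c$. Now apply Fej\'er's theorem.
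\end{proof}

\begin{lem}\label{theta}
Let $A$ be a lattice with $A^\vee\subset A$, and let $r=d+1$. There is a continuous map $\phi$ from $V$ to the unit row vectors of $\mathbb C^r$ such that
\begin{equation}\label{automorphy}
\phi(v+b)=(-1)^{\q(b)}e^{\pi i\omega(b,v)}\phi(v),\quad\text{for all }b\in A^\vee,\ v\in V.
\end{equation}
\end{lem}

\begin{proof}
The form $\omega$ is integral on $A^\vee$. Together with the defining identity of $\q$, this shows that the factor in \eqref{automorphy} is a cocycle for $A^\vee\curvearrowright V$. It defines a Hermitian line bundle on the torus $V/A^\vee$, which has dimension $2d$. The sum of $r$ copies of this bundle has real rank greater than $2d$, so it has a nowhere vanishing section. Normalize that section.
\end{proof}

\section{Isomorphism results for lattice systems}\label{isosec}

\begin{proof}[Proof of Theorem \ref{iso}]
We work in $\mathbb M_r(C_r^*(\Pi))$ and regard each $u_g$ as a scalar matrix. Let $\Tr$ be the sum of the diagonal entries, and put $\tau_r=\tau\circ\Tr$.

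For every vertex $x\in Z$ choose $\phi_x$ as in Lemma \ref{theta}, with $A=A_x$. Then $\phi_x\phi_x^*=1$. For vertices $x,y$ that are equal or adjacent, and for $s\in S$, consider the matrix-valued functions
\[
w(x,y)=\phi_x^*\phi_y,\qquad e_x=w(x,x),\qquad D(s,x)=\phi_{sx}^*\,{}^s\phi_x .
\]
The factor in \eqref{automorphy} does not depend on the lattice. Hence, for any two vertices $x,y$, the function $\phi_x^*\phi_y$ is periodic under $A_x^\vee\cap A_y^\vee=(A_x+A_y)^\vee$. By Lemma \ref{support},
\begin{equation}\label{wsupp}
\phi_x^*\phi_y\ \text{ is supported on }\ 2(A_x+A_y).
\end{equation}
For adjacent $x,y$, the lattice $A_x+A_y$ is $A_x$ or $A_y$. So we may view $w(x,y)$ as an element of $\mathbb M_r(C_r^*(\Pi))$.

By \eqref{kappa} and \eqref{automorphy}, translation by $b\in A_{sx}^\vee$ multiplies $D(s,x)$ by $(-1)^{\omega(\kappa(s),b)}$. Thus $D(s,x)\in\mathbb M_r(C^*(A_{sx}))$, and
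\begin{equation}\label{Dsupp}
D(s,x)\ \text{ is supported on }\ \{a\in A_{sx}:a\equiv\kappa(s)\bmod 2M\}.
\end{equation}

Each $e_x$ is a projection with $\Tr(e_x)=1$, and $w(y,x)=w(x,y)^*$. Whenever $x,y,z$ lie in a common simplex, $w(x,y)w(y,z)=w(x,z)$. Indeed, this is an identity of functions in the algebra attached to the top vertex of the simplex.

Fix a vertex $o$ and put $e=e_o$. Since $Z$ is simply connected, the product
\[
W_x=e\,w(x_0,x_1)w(x_1,x_2)\cdots w(x_{k-1},x_k)
\]
does not depend on the choice of an edge path $o=x_0,\dots,x_k=x$. It satisfies
\[
W_xW_x^*=e,\qquad W_x^*W_x=e_x,\qquad W_y=W_xw(x,y)\ \text{ for adjacent }x,y .
\]

\begin{claim}\label{hom}
There is a homomorphism $\theta$ from $\Pi$ to the unitary group of $e\mathbb M_r(C_r^*(\Pi))e$ such that, for every vertex $x$,
\[
\theta(a)=W_xu_aW_x^*\quad(a\in A_x),\qquad\theta(s)=W_{sx}D(s,x)u_sW_x^*\quad(s\in S).
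\]
\end{claim}

\begin{claimproof}{hom}
For $a\in A_x$ the unitary $u_a$ commutes with $e_x$, so the first formula defines a unitary representation of $A_x$ in the corner. If $x<y$, then $u_a$ also commutes with $w(x,y)$, so $W_yu_aW_y^*=W_xu_aW_x^*$. By the definition of $N$, we obtain a representation of $N$.

We have $D(s,x)^*D(s,x)={}^se_x$ and $D(s,x)D(s,x)^*=e_{sx}$, so the second formula defines a unitary in the corner. For adjacent $x,y$, we have the identity of functions
\[
w(sx,sy)\,D(s,y)\,{}^sw(y,x)=D(s,x).
\]
It shows that this unitary does not depend on $x$. The identity $D(s,tx)\,{}^sD(t,x)=D(st,x)$ gives $\theta(s)\theta(t)=\theta(st)$. Finally, for $a\in A_x$,
\[
\theta(s)\theta(a)\theta(s)^*=W_{sx}D(s,x)u_{sa}D(s,x)^*W_{sx}^*=\theta(sa),
\]
where $sa\in A_{sx}$ is the image of $a$ under $s$.
\end{claimproof}

\begin{claim}\label{grading}
If $\pi(g)=(c,s)$, then $\theta(g)$ is supported on $\pi^{-1}(c+\kappa(s),s)$.
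\end{claim}

\begin{claimproof}{grading}
By \eqref{wsupp}, every $W_x$ is supported on $\ker\pi$. This proves the claim for $g\in A_x$, and hence for $g\in N$. For $g\in S$ it follows from \eqref{Dsupp}. The general case follows by multiplying.
\end{claimproof}

The next step is the only one that uses non-positive curvature.

\begin{claim}\label{trace}
We have $\tau_r(e)=1$, and $\tau_r(\theta(g))=0$ for every $g\neq1$.
\end{claim}

\begin{claimproof}{trace}
For $a\in A_o$ we have $\Tr(\theta(a))=u_a$. Together with Claim \ref{grading}, this reduces us to the case $g\in N\setminus A_o$. Then $go\neq o$.

Cut the geodesic of $X$ from $o$ to $go$ into finitely many nondegenerate segments, each with its interior in one open simplex. Write these as $g_i[\eta_{i-1},\eta_i]$, for $1\leq i\leq k$, where $g_i\in N$, $[\eta_{i-1},\eta_i]\subset Z$, and $\eta_0=\eta_k=o$. Put $g_0=1$, $g_{k+1}=g$, and $a_i=g_i^{-1}g_{i+1}$. Then $g=a_0a_1\cdots a_k$.

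Let $y_i$ be the vertex of least type of the open simplex containing $\eta_i$. Then $a_i\in A_{y_i}$. Let $z_i$ be the vertex of least type of the open simplex containing $(\eta_{i-1},\eta_i)$, and put $z_0=z_{k+1}=o$. Then $z_i,z_{i+1}\leq y_i$, and for $1\leq i\leq k$ the group $A_{z_i}$ fixes $[\eta_{i-1},\eta_i]$ pointwise. Since $W_{y_{i-1}}^*W_{y_i}=w(y_{i-1},z_i)w(z_i,y_i)$, we get
\[
\theta(g)=\prod_{i=0}^kW_{y_i}u_{a_i}W_{y_i}^*=\prod_{i=0}^k\big(w(z_i,y_i)\,u_{a_i}\,w(y_i,z_{i+1})\big).
\]
The $i$-th factor on the right lies in $\mathbb M_r(C^*(A_{y_i}))$, where it is the function $u_{a_i}\phi_{z_i}^*\phi_{z_{i+1}}$. By \eqref{wsupp} it is supported on $A_{z_i}a_iA_{z_{i+1}}$. It therefore suffices to prove that $a_0'\cdots a_k'\neq1$ whenever $a_i'\in A_{z_i}a_iA_{z_{i+1}}$ for all $i$.

Put $g_i'=a_0'\cdots a_{i-1}'$. The segments $g_i'[\eta_{i-1},\eta_i]$, $1\leq i\leq k$, form a path from $o$ to $a_0'\cdots a_k'o$. For $1\leq i<k$ write $a_i'=b\,a_ib'$, with $b\in A_{z_i}$ and $b'\in A_{z_{i+1}}$. Then
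\[
[\eta_{i-1},\eta_i]\cup a_i'[\eta_i,\eta_{i+1}]=b\,\big([\eta_{i-1},\eta_i]\cup a_i[\eta_i,\eta_{i+1}]\big),
\]
and the right side is a translate of a piece of the original geodesic. So the new path is a local geodesic of positive length. Since $X$ is CAT(0), it is a geodesic, and its endpoints are distinct.
\end{claimproof}

The trace $\tau_r$ is faithful. So by Claim \ref{trace}, the map $u_g\mapsto\theta(g)$ extends to a normal trace-preserving embedding $\LL(\Pi)\to e\mathbb M_r(\LL(\Pi))e$, which we still denote by $\theta$.

\begin{claim}\label{onto}
We have $\theta(C_r^*(\Pi))=e\mathbb M_r(C_r^*(\Pi))e$.
\end{claim}

\begin{claimproof}{onto}
Put $\mathcal I=\theta(C_r^*(\Pi))$, and let $E_{ij}$ be the matrix units. Define
\[
\mathcal D=\{b\in C_r^*(\Pi):e(E_{ij}\otimes b)e\in\mathcal I\text{ for all }i,j\}.
\]
We must show that $\mathcal D=C_r^*(\Pi)$. It is a closed self-adjoint subspace. It is also a subalgebra, because $\Tr(e)=1$ gives
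\[
\sum_je(E_{ij}\otimes b)e(E_{jl}\otimes b')e=e(E_{il}\otimes bb')e .
\]
Since $e$ has rank one pointwise, $e\mathbb M_r(C^*(A_o))e=eC^*(A_o)\subset\mathcal I$. So $C^*(A_o)\subset\mathcal D$. Moreover, the entries of any $T\in\mathcal I$ belong to $\mathcal D$, because $e(E_{il}\otimes T_{jk})e=(eE_{ij}e)T(eE_{kl}e)$.

We show by induction along edge paths that $C^*(A_x)\subset\mathcal D$ and $W_x\in\mathbb M_r(\mathcal D)$ for all $x$. This holds for $x=o$. Assume it holds for $x$, and let $y$ be adjacent to $x$. If $y<x$, then $C^*(A_y)\subset C^*(A_x)$. If $y>x$, then for $a\in A_y$ we have
\[
u_a=\Tr(e_xu_a)=\Tr\big(W_x^*\theta(a)W_x\big)\in\mathcal D .
\]
In both cases $C^*(A_y)\subset\mathcal D$, and then $W_y=W_xw(x,y)\in\mathbb M_r(\mathcal D)$. Finally, for $s\in S$,
\[
u_s=\Tr({}^se\,u_s)=\Tr\big(D(s,o)^*W_{so}^*\theta(s)\big)\in\mathcal D .
\]
So $\mathcal D$ contains $u_g$ for all $g$ in a generating set of $\Pi$.
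\end{claimproof}

By Claim \ref{grading}, $\theta(g)$ is supported on $H$ if $g\in G$, and on $\Pi\setminus H$ if $g\notin G$. Thus $\theta$ intertwines the conditional expectation associated with $G$ and the entrywise conditional expectation associated with $H$. Note that $e$ is supported on $2A_o\subset H$. Claim \ref{onto} now yields
\[
\theta(C_r^*(G))=e\mathbb M_r(C_r^*(H))e,\qquad\theta(\LL(G))=e\mathbb M_r(\LL(H))e,\qquad\theta(\LL(\Pi))=e\mathbb M_r(\LL(\Pi))e .
\]
The projection $e$ has rank one at every point of the torus dual to $2A_o$. It is therefore full, which proves the statement about C$^*$-algebras. For the same reason, it is equivalent to $E_{11}$ through a partial isometry in $\mathbb M_r(\LL(2A_o))$. Conjugating $\theta$ by this partial isometry gives an automorphism of $\LL(\Pi)$ that maps $\LL(G)$ onto $\LL(H)$.
\end{proof}

\section{Non-isomorphism and automorphisms}\label{nonisosec}

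We return to the system of Section \ref{groups}. Write $M_\Q=M\otimes\Q$, and let $\rho\colon\Pi\to S\to\mathrm{GL}(M_\Q)$ be the linear action. The maps $N\to M$ and $\rho$ combine to a homomorphism $\Pi\to M\rtimes\rho(S)$.

Fix a vertex $o$. The subgroups $A_x<\Pi$ are abelian, pairwise commensurable, and permuted by $S$. So $\Pi$ commensurates $A_o$. Conjugation by $g\in\Pi$ agrees with $\rho(g)$ on a finite index subgroup of $A_o$.

\subsection{The two groups are not isomorphic}

\begin{proof}[Proof of Theorem \ref{example}(c)]
Suppose that $\varphi\colon G\to H$ is an isomorphism. Note that $G$ contains $2A_o$ and $S$.

\begin{claim}\label{canon}
The subgroup $C=\varphi(2A_o)$ is commensurable with $A_o$.
\end{claim}

\begin{claimproof}{canon}
The group $C\cong\Z^{32}$ is commensurated by $H$. Each of its elements is elliptic or hyperbolic on $X$ \cite{Br99}. Suppose that $c\in C$ is hyperbolic. For $h\in H$, a nontrivial power of $hch^{-1}$ lies in $C$, so it commutes with $c$ and has the same axis. Then $H$ preserves the pair of endpoints of this axis, contrary to Lemma \ref{noorbit}.

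So every element of $C$ is elliptic. Since $X$ is locally finite, $C_1=C\cap(A_o\rtimes\Gamma)$ has finite index in $C$. It is commensurated by $H\cap(A_o\rtimes\Gamma)$, which maps onto $\Gamma$. Thus the image of $C_1$ in $\Gamma$ is abelian and commensurated by $\Gamma$. The identity component of its Zariski closure is then an abelian normal subgroup of $\Sp_4$, so it is trivial. Hence $C\cap A_o$ has finite index in $C$. Having rank $32$, it also has finite index in $A_o$.
\end{claimproof}

\begin{claim}\label{H1}
We have $H^1(S,M_\Q)=0$.
\end{claim}

\begin{claimproof}{H1}
Choose $\gamma_0\in\Gamma$ without the eigenvalue $1$. Given a cocycle $b$, we may subtract a coboundary so that $b(\gamma_0)=0$. For $\lambda\in\Lambda$, the relation $\lambda\gamma_0=\gamma_0\lambda$ gives $\gamma_0b(\lambda)=b(\lambda)$, so $b(\lambda)=0$. For $\gamma\in\Gamma$, the vector $b(\gamma)$ is then $\Lambda$-invariant. It vanishes by \eqref{nocore}.
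\end{claimproof}

\begin{claim}\label{nonsplit}
There is no $v\in M_\Q$ such that, for every $\gamma\in\Gamma$, the vector $v-\gamma v$ lies in $M$ and reduces to $\kappa(\gamma)$ modulo $2M$.
\end{claim}

\begin{claimproof}{nonsplit}
Suppose that $v=(v_1,\dots,v_8)\in(\Q^4)^8$ is such a vector. For $c\in\Z^4$, the group $\Gamma$ contains the transvection $\gamma_c(y)=y+3\langle c,y\rangle c$. Letting $c$ run over a basis shows that the $v_i$ have odd denominators. So $v$ has a reduction $\bar v\in M/2M$, and $\kappa(\gamma)=\bar v+\gamma\bar v$.

By \eqref{kappa}, the quadratic form $\q'=\q+\omega(\bar v,\cdot)$ is $\Gamma$-invariant. Restrict it to the first summand $\F_2^4$. There we have
\[
\q'(\gamma_cy)=\q'(y)+\langle c,y\rangle(\q'(c)+1).
\]
Hence $\q'(c)=1$ for all $c\neq0$. But if $c,c'$ are distinct, nonzero and orthogonal, then $\q'(c+c')=\q'(c)+\q'(c')=0$, a contradiction.
\end{claimproof}

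By Claim \ref{canon}, $\varphi$ restricts to an isomorphism between two finite index subgroups of $A_o$. This restriction extends to some $T\in\mathrm{GL}(M_\Q)$, and $\rho(\varphi(g))=T\rho(g)T^{-1}$ for all $g\in G$. Since $\rho(G)=\rho(S)=\rho(H)$, it follows that $\rho(\varphi(S))=\rho(S)$.

For $s\in S$, write the image of $\varphi(s)$ in $M\rtimes\rho(S)$ as $(b(s),\rho(\varphi(s)))$. Then $T^{-1}b$ is a cocycle for $\rho$. By Claim \ref{H1}, there is $v\in M_\Q$ with
\[
b(s)=v-\rho(\varphi(s))v,\quad\text{for all }s\in S.
\]
Given $\gamma\in\Gamma$, choose $s\in S$ with $\rho(\varphi(s))=\rho(\gamma)$. Then $v-\gamma v=b(s)\in M$. Since $\varphi(s)\in H$ and $\kappa$ depends only on the linear action, \eqref{GH} shows that $b(s)$ reduces to $\kappa(\gamma)$. This contradicts Claim \ref{nonsplit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $G$ and $H$ from Theorem \ref{example}. They have finite index in $\Pi$, so they are finitely presented, torsion-free and C$^*$-simple, and have property (T). They are not isomorphic. By Theorem \ref{iso}, $\LL(G)\cong\LL(H)$, and $C_r^*(G)$ is a full corner of a matrix algebra over $C_r^*(H)$. The latter implies stable isomorphism \cite{Br77}.
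\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Corollary \ref{aut}]
Suppose that the automorphism given by Theorem \ref{iso} has the stated form, and put $G_1=\delta(G)$. Then $w\LL(G_1)w^*=\LL(H)$. Hence $\ell^2(H)w=w\,\ell^2(G_1)$ is an $\LL(H)$--$\LL(G_1)$ sub-bimodule of $\ell^2\Pi$, of dimension $1$ on each side.

Let $K\subset G_1\cap H$ be a normal subgroup of finite index in $\Pi$. Since $\Pi$ is icc, $\LL(K)'\cap\LL(\Pi)=\mathbb C$. So the $\LL(K)$-bimodules $\ell^2(gK)$, for $gK\in\Pi/K$, are irreducible and pairwise inequivalent. Our sub-bimodule is therefore $\ell^2(\Sigma)$, for a set $\Sigma$ with $H\Sigma G_1=\Sigma$. Comparing dimensions gives $\Sigma=Hg=gG_1$ for some $g\in\Pi$. Then $H\cong G_1\cong G$, contrary to Theorem \ref{example}(c).
\end{proof}

\end{document}
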